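\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\df}{\textbf}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\pfin}{p_{\mathrm{fin}}}
\newcommand{\psurf}{p_{\mathrm{surf}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}

\title{Percolation of finite clusters\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Remove the infinite open cluster from bond percolation on $\Z^d$. We prove
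that, for every $d\ge3$, what remains has an infinite component when $p$ is
slightly larger than $\pc$. That is, the critical point $\pfin$ of Grimmett,
Holroyd and Kozma satisfies $\pfin>\pc$. This was known for $d\ge10$, and it is
false for $d=2$. The result extends to spread-out models of any range, and it
survives the removal of a neighbourhood of the cluster of any fixed width. It
follows that infinite dual surfaces exist above $\pc$ for all $d\ge3$. The only
fact needed about the critical model is the recent theorem that it has no
infinite cluster.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In two dimensions, the infinite cluster of supercritical percolation surrounds
every point with circuits, and its removal breaks the lattice into finite
pieces. In three or more dimensions a path can go around a circuit, and it
takes a surface to stop it. One therefore expects an interval of parameters in
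which the infinite cluster and its complement percolate together.

Consider bond percolation on $\Z^d$ with parameter $p$ and critical
probability $\pc$. Let $X$ be the subgraph of $\Z^d$ induced by the vertices
whose open clusters are finite. Following Grimmett, Holroyd and Kozma
\cite{GHK}, write $\pfin$ for the supremum of those $p$ for which $X$ has an
infinite component with positive probability. Then $\pfin\ge\pc$ always, and
equality holds when $d=2$. We settle all the remaining dimensions.

\begin{thm}\label{main}
If $d\ge3$ then $\pc<\pfin$.
\end{thm}

The inequality was proved in \cite{GHK} for $d\ge19$, by way of the one-arm
estimate of Kozma and Nachmias \cite{KNa}, and the work of Fitzner and van der
Hofstad \cite{FH} extends that proof to $d\ge11$. Bock, Damron, Newman and
Sidoravicius \cite{BDNS} reached $d\ge10$ by showing that the isolated vertices
alone percolate above $\pc$. Their argument covers $d\ge7$ if simulated values
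of $\pc$ are accepted. To our knowledge the cases $3\le d\le9$ were open.

The method of \cite{GHK} needs the critical one-arm probability at distance $n$
to be at most a small multiple of $1/n$, which is thought to be false for
$d=3,4$. We use no rate of decay. It is enough for us that there is no infinite
cluster at $\pc$, a fact established in all dimensions in 2026 (see
Section~\ref{sec:not}).

Theorem~\ref{main} is a special case of Theorem~\ref{general}, which allows a
spread-out model of any range, and allows the infinite cluster to be fattened
by any fixed amount before it is removed. For $d\ge3$, this is
\cite[Thm~4.1]{GHK} without its one-arm hypothesis.

There is a consequence for the dual model. Each closed edge of $\Z^d$ is
crossed by a $(d-1)$-dimensional unit cube, called an open \df{plaquette}. A
\df{surface} is a set of plaquettes that is connected through
$(d-2)$-dimensional faces and contains each such face an even number of times.
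Let $\psurf$ be the supremum of those $p$ for which there is an infinite
surface of open plaquettes. Since $\pfin\le\psurf$ by \cite[Thm~1.2]{GHK}, we
obtain the following.

\begin{cor}\label{surf}
If $d\ge3$ then $\pc<\psurf$.
\end{cor}

Theorem~\ref{main} and Corollary~\ref{surf} answer the first two of the three
open questions in \cite{GHK}.

Here is the idea of the proof. We work just \emph{below} $\pc$ and mark a
sparse random set of vertices, in such a way that the marked clusters cover the
infinite cluster at a parameter just above $\pc$. We look for a path of $X$
along the boundary of the set $M$ of vertices joined to a half-space. Since
$d\ge3$, only a long chain of marked clusters lying against $M$ can block the
way. Given such a chain, we weld its clusters to one another and to $M$ so as
to form a ladder. The joints of the ladder can be located one after another in
the modified configuration. This bounds the probability of the chain by a
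constant for each joint, whatever the sizes of the clusters. We then make the
constant small. Near at least half of the joints, one of two things happens.
Either there is an unlikely open path that the ladder does not need, or there
are many places at which an extra rung can be inserted and later found again.

Some ingredients are familiar. The marks are the ghost field of \cite{AB}. The
use of the scarcity of branch points goes back to Burton and Keane \cite{BK},
and to the planar five-arm argument of \cite{KSZ}. Counting by one-to-many
local modifications is used, for example, in \cite{DST}.

Section~\ref{sec:not} fixes notation and lists the results that we quote.
Section~\ref{sec:top} contains the topological step. In Section~\ref{sec:perc}
the main theorem is deduced from an estimate for chains, which is proved in
Section~\ref{sec:chain}.

\section{Notation}\label{sec:not}

Write $\|\cdot\|$ for the $L^\infty$ norm on $\Z^d$. Let $\L_0$ be the
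nearest-neighbour lattice. For $S\ge1$, let $\L_S$ be the \df{spread-out}
lattice, in which $x$ and $y$ are adjacent when $0<\|x-y\|\le S$. Bond
percolation on $\L_S$ has law $\P_p$ and critical probability $\pc^S\in(0,1)$.
In any graph, $\dist$ denotes graph distance, $C_x$ is the open cluster of $x$,
and $|C_x|$ is its number of vertices.

For $F\ge0$, let $X^F$ be the subgraph of $\L_0$ induced by those $x$ such that
$\|x-y\|>F$ for every $y$ in an infinite open cluster of $\L_S$. Put
\[
\pfin^S(F):=\sup\{p:\P_p(X^F\text{ has an infinite component})>0\},
\]
so that $\pfin=\pfin^0(0)$.

A \df{$*$-path} in $\Z^3$ is a sequence of distinct points in which consecutive
points are at $\|\cdot\|$-distance $1$. A \df{bridge} of a graph is an edge
that lies on no cycle. Deleting the bridges of a connected graph leaves its
\df{$2$-edge-connected components}, which are the nodes of a tree whose edges
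are the bridges.

We quote four results.

\begin{enumerate}
\item[(A)] \emph{For $d\ge2$ and $S\ge0$, percolation on $\L_S$ at $p=\pc^S$
has a.s.\ no infinite cluster.}

For $S=0$, Kozma and Nitzan \cite{KNi} reduced this statement to a correlation
inequality, which was proved in \cite{Leder} (with a formal verification) and
in \cite{OAI}. See \cite{BR,Gou} for expositions. For $S\ge1$ it is
\cite[Cor.~1.3]{Pei}. These sources are recent preprints.

\item[(B)] \emph{For $p<\pc^S$ there exists $c>0$ such that
$\P_p(|C_0|>n)\le e^{-cn}$ for all $n\ge1$.}

See \cite[Thm~6.75]{G99} for $S=0$, and \cite{AV} in general.

\item[(C)] \emph{Consider finitely many independent Bernoulli variables, and
events $E_1,\dots,E_k$. The probability that there are disjoint sets of
variables whose values guarantee $E_1,\dots,E_k$ respectively is at most
$\prod_i\P(E_i)$.}

This is Reimer's inequality \cite{Rei}, iterated.

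\item[(D)] \emph{Colour each point of a rectangular box in $\Z^3$ with one of
the colours $1,2,3$. For some $i$, a $*$-path of colour $i$ in the box joins
the two faces perpendicular to the $i$th axis.}

This is Gale's Hex theorem \cite{Gale}. It is stated there for cubes, and the
general case follows by projecting a large cube onto the box.
\end{enumerate}

\section{Topological lemma}\label{sec:top}

The assumption $d\ge3$ enters only through the next lemma. It says that a
two-dimensional layer cannot be cut up by small obstacles. Define the wedge
\[
\W:=\{x\in\Z^3:x_1\ge0,\ 0\le x_3\le x_2\}.
\]

\begin{lemma}\label{topo}
Let $D\subseteq Y\subseteq\Z^3$, and suppose that
\begin{enumerate}
\item[(i)] for all large $n$, every $*$-path in $[0,n]^3$ from $\{x_1=0\}$ to
$\{x_1=n\}$ meets $Y$;
\item[(ii)] for each $m$, only finitely many $x\in Y\cap\W$ have $x_2=m$;
\item[(iii)] only finitely many $x\in\W$ are joined by a $*$-path in $D$ to a
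point $y$ with $\|y-x\|\ge x_2/4$.
\end{enumerate}
Then $Y\sm D$ contains an infinite $*$-path.
\end{lemma}

\begin{proof}
Choose $m\ge2$ larger than the second coordinate of every point in (iii). For
large $n$, colour the box $[0,n]\times[m,n]\times[0,n]$ as follows. Points that
lie in $D$ or outside $\W$ have colour $3$. The remaining points of $Y$ have
colour $2$, and all other points have colour $1$.

By (i), no path of colour $1$ crosses the box in direction $1$. Suppose that a
path of colour $3$ crosses it in direction $3$, starting at $x$ with $x_3=0$.
The difference between the second and third coordinates starts at $x_2$, ends
at a non-positive value, and changes by at most $2$ at each step. Let $y$ be
the first point of the path with $y_2-y_3\le1$. Up to and including $y$ the
path lies in $\W$, and hence in $D$. Also $\|y-x\|\ge(x_2-1)/2\ge x_2/4$. This
contradicts the choice of $m$.

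By (D), a $*$-path in $(Y\sm D)\cap\W$ joins $\{x_2=m\}$ to $\{x_2=n\}$. By
(ii), some fixed point is the start of such paths for infinitely many $n$, and
the claim follows.
\end{proof}

\section{Percolation of finite clusters}\label{sec:perc}

\begin{thm}\label{general}
Let $d\ge3$ and $S,F\ge0$. Then $\pc^S<\pfin^S(F)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Take $S=F=0$ in Theorem~\ref{general}.
\end{proof}

The main estimate holds on a general graph, and we introduce it next. Let $G$
be a graph and $H$ a set of its vertices. Each edge is open with probability
$p$, and each vertex is \df{marked} with probability $h$, all independently. A
cluster is marked if it contains a marked vertex.

Let $M$ be the union of the open clusters that meet $H$. A \df{cell} is a
marked cluster disjoint from $M$. Write $G-M$ for the graph obtained by
deleting the vertices of $M$. For $z\notin M$, let $B(z,n)$ be the ball of
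radius $n$ about $z$ \emph{in the graph $G-M$}. Such balls are connected and
avoid $M$.

Fix an integer $r\ge1$. A \df{chain} from $o$ to $w$ is a sequence
$o=z_1,z_2,\dots,z_n=w$ of vertices outside $M$, each having a neighbour in
$M$, such that
\begin{equation}\label{chain}
B(z_t,r)\cap B(z_{t+1},r)\text{ contains a vertex $v_t$ of some cell},
\qquad 1\le t<n.
\end{equation}

\begin{prop}\label{key}
Let $\Delta\ge2$, $r\ge1$ and $\eps>0$, and let $\phi(n)\to0$ as $n\to\infty$.
There exist $\mu>0$ and $R,C<\infty$, depending only on $\Delta,r,\eps,\phi$,
with the following property. Let $G$ be finite with degrees at most $\Delta$,
let $\eps\le p\le1-\eps$, and suppose that, for every vertex $x$ and every $n$,
\begin{equation}\label{hyp}
\P(|C_x|\ge n)\le\phi(n),\qquad \P(C_x\text{ is marked})\le\mu.
\end{equation}
Then, for any $H$, any vertices $o,w$, and any $\ell\ge1$,
\[
\P\bigl(\text{there is a chain from $o$ to $w$, and no cell has more than
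$\ell$ vertices}\bigr)\le C\,2^{-\dist(o,w)/(2R+\ell)}.
\]
\end{prop}

The essential point is that $\mu$ does not depend on $p$ or $\ell$. We postpone
the proof to Section~\ref{sec:chain}.

\begin{proof}[Proof of Theorem \ref{general}]
We work on $\L_S$, whose degree is denoted $\Delta$, and write $\pc$ for
$\pc^S$. Put
\[
\kappa=d(F+2),\qquad r=2\kappa+2,\qquad \eps=\min\{\tfrac12\pc,1-\pc\},\qquad
\phi(n)=\P_{\pc}(|C_0|\ge n).
\]
By (A), $\phi(n)\to0$. Let $\mu$ be given by Proposition~\ref{key}. By (A)
again, we may choose $h>0$ with $1-\E_{\pc}(1-h)^{|C_0|}\le\mu$. By
monotonicity, \eqref{hyp} then holds on every finite subgraph of $\L_S$ for
every $p\le\pc$.

We first couple the marks with a supercritical process. Define $\eta>0$ by
$1-(1-\eta)^\Delta=h$, and fix $p\in[\frac12\pc,\pc)$ so close to $\pc$ that
\[
p':=p+(1-p)\eta^2>\pc.
\]
Take percolation with parameter $p$ and, independently, declare each half-edge
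active with probability $\eta$. Mark a vertex if one of its half-edges is
active. The marks are then independent with density $h$. Opening in addition
every edge whose two halves are active yields percolation with parameter $p'$.
The $p$-clusters are finite, so any $p$-cluster inside an infinite $p'$-cluster
is left by an added edge, and is therefore marked.

Let $\Gamma$ be the union of the marked $p$-clusters. It now suffices to show
that a.s.\ there is an infinite connected subset of $\L_0$ at
$\|\cdot\|$-distance greater than $F$ from $\Gamma$, for then
$\pfin^S(F)\ge p'$. From here on, `open' refers to parameter $p$, and $c,C$
denote positive constants that may depend on $p$.

Take $H=\{x\in\Z^d:x_1\le0\}$, and identify $\Z^3$ with
$\Z^3\times\{0\}^{d-3}$. We shall apply Lemma~\ref{topo} to
\begin{align*}
Y&=\{x\in\Z^3:\kappa<\dist(x,M)\le\kappa+3\},\\
D&=\{x\in Y:\|x-v\|\le F+1\text{ for some }v\in\Gamma\}.
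\end{align*}

Every $*$-path $u_1,\dots,u_k$ in $D$ gives rise to a chain. Indeed, choose
$v_t\in\Gamma$ with $\|v_t-u_t\|\le F+1$. Let $z_t$ be the last vertex outside
$M$ on a shortest path from $u_t$ to $M$, so that $u_t\in B(z_t,\kappa+2)$. The
vertex $v_t$ is within graph distance $\kappa$ of both $u_t$ and $u_{t+1}$, and
no vertex within distance $\kappa$ of either of these lies in $M$. Hence $v_t$
belongs to a cell, and \eqref{chain} holds.

We claim that, uniformly in $x\in\Z^3$,
\begin{equation}\label{Ddecay}
\P\bigl(\text{a $*$-path in $D$ joins $x$ to some $y$ with $\|y-x\|\ge n$}\bigr)
\le Ce^{-c\sqrt n}.
\end{equation}
Let $n$ be large, and let $G$ be the subgraph of $\L_S$ induced by
$x+[-3n,3n]^d$, with the part of $H$ that it contains. By (B), outside an event
of probability $Cn^de^{-c\sqrt n}$, every cluster of $\L_S$ that meets $G$ has
at most $\sqrt n$ vertices. In that case $M$ and the cells, within
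$x+[-2n,2n]^d$, are the same whether they are defined in $G$ or in $\L_S$. The
$*$-path, stopped on reaching distance $n$, then yields a chain in $G$ whose
ends are at distance at least $cn$. Apply Proposition~\ref{key} with
$\ell=\sqrt n$, and sum over the $O(n^{2d})$ possible pairs of ends. This
proves \eqref{Ddecay}.

By (B) we also have
\begin{equation}\label{Mdecay}
\P\bigl(\dist(x,M)\le\kappa+3\bigr)\le Ce^{-cx_1},\qquad x_1\ge0.
\end{equation}
The hypotheses of Lemma~\ref{topo} now hold a.s., by the Borel--Cantelli lemma.
For (i), \eqref{Mdecay} shows that, for all large $n$, every point of
$\{n\}\times[0,n]^2$ is at distance more than $\kappa+3$ from $M$. The plane
$\{x_1=0\}$ lies in $M$, and the distance to $M$ changes by at most $3$ at each
step of a $*$-path, so such a path must meet $Y$. Condition (ii) follows from
\eqref{Mdecay}. For (iii), the probability that $x$ has the stated property is
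at most $C\min\{e^{-cx_1},e^{-c\sqrt{x_2}}\}$, which is summable over $\W$.

Thus $Y\sm D$ contains an infinite $*$-path. Its points are at
$\|\cdot\|$-distance at least $F+2$ from $\Gamma$. Joining consecutive points by
shortest nearest-neighbour paths, we obtain the required set.
\end{proof}

\section{Chains and ladders}\label{sec:chain}

This section is the proof of Proposition~\ref{key}. We extract from a chain a
short sequence of balls and cells, and modify the configuration along it. We
then show that the modification can be undone from a small amount of
information, and count.

We begin with the constants. A ball of radius $n$ has at most
$\nu(n):=\Delta^{n+1}$ vertices. A number $Q\ge1$, depending only on $\Delta$
and $\eps$, is defined in \eqref{Q} below. Put
\[
q=Q^{\nu(r)},\qquad J=\lceil256q^3\rceil,\qquad K=2J+2.
\]
Let $n_0=r$, and choose integers $n_1,\dots,n_{K+1}$ in turn so that
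\begin{equation}\label{scales}
n_{j+1}\ge n_j+4r,\qquad
16q\,Q^{\nu(n_j)}\phi(n_{j+1}-n_j)\le2^{-j-5}.
\end{equation}
Finally, put
\[
L=2n_{K+1},\qquad R=n_{K+1}+\nu(L),\qquad \mu=\bigl(16Q^{\nu(R)}\bigr)^{-3}.
\]

We may assume that $o\ne w$. Let $\om$ be a configuration of edges and marks in
the event of the proposition, and let $z_1,\dots,z_n$ be a chain, with $v_t$ as
in \eqref{chain}. Every choice below, except that of the sets $U_i$, is made by
a fixed rule.

\subsection*{The skeleton}

A cell \df{appears} at time $t$ if $t$ is the least index for which it meets
$B(z_t,r)$. Form a graph whose \df{nodes} are the cells, together with the
balls $B(z_t,R)$ for which $t=1$, or $t=n$, or some cell appears at time $t$.
Two nodes are adjacent if they intersect.

If a cell appears at time $t>1$, then $B(z_t,R)$ meets both that cell and the
cell of $v_{t-1}$, which appeared earlier. By induction, every cell that
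appears is connected in this graph to $B(z_1,R)$. So is $B(z_n,R)$, since it
contains $v_{n-1}$. The \df{skeleton} is a shortest path of nodes between these
two \df{end balls}. Its non-consecutive nodes are disjoint, and a cell outside
it meets at most three of its nodes. If the skeleton has $b$ balls besides the
end balls, then it has at most $b+1$ cells, and so
\begin{equation}\label{length}
\dist(o,w)\le(b+2)(2R+\ell).
\end{equation}

Each of these $b$ balls meets at least two cells. Call it \df{rich} if it meets
a cell outside the skeleton, and \df{clean} otherwise. A clean ball $B(z_t,R)$
meets exactly two cells, namely its neighbours in the skeleton, and it is
therefore disjoint from every other ball of the skeleton. Both cells meet
$B(z_t,r)$. One of them appears at time $t$. The other contains $v_{t-1}$, and
is called the \df{old} cell of the ball.

Direct the skeleton so that at least half of the clean balls come just after
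their old cells. These balls are \df{forward}, and the other clean balls are
\df{backward}. We treat the case in which the direction is from $o$ to $w$. The
other case is the same with the names $o$ and $w$ exchanged, and it contributes
a factor $2$ at the end.

\begin{lemma}\label{dichotomy}
Let $B(z,R)$ be a forward ball, with $z=z_t$ and old cell $V$. At least one of
the following holds.
\begin{enumerate}
\item[(a)] For some $0\le j\le K$, there are two edge-disjoint open paths in
$V$ from $B(z,n_j)$ to the complement of $B(z,n_{j+1})$.
\item[(b)] There are sets $N_0\subseteq\dots\subseteq N_K$ with
\[
V\cap B(z,n_j)\subseteq N_j\subseteq V\cap B(z,n_{j+1}),
\]
such that exactly one open edge $e_j$ leaves $N_j$. Moreover there are disjoint
balls $U^1,\dots,U^J$ of radius $r$, centred at neighbours of $M$ and contained
in $B(z,n_K)\sm B(z,n_1)$, such that $U^k$ meets both $N_{2k}$ and
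$V\sm N_{2k}$, and meets no cell other than $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cell $V$ meets $B(z,n_0)$, and it also meets a ball of the skeleton that is
disjoint from $B(z,R)$. Suppose that (a) fails. By Menger's theorem, for each
$j$ a single open edge $e_j$ separates the non-empty sets $V\cap B(z,n_j)$ and
$V\sm B(z,n_{j+1})$. Its removal splits $V$ into two connected parts, one
containing each set. Let $N_j$ be the part containing the first.

Fix $1\le k\le J$. We have $v_{t-1}\in N_0$. Let $s$ be least such that
$v_s,\dots,v_{t-1}$ all lie in $N_{2k}$, and put $U^k=B(z_s,r)$. Since $U^k$
contains $v_s$, it lies in $B(z,n_{2k+1}+2r)$, and so in $B(z,R)$. The latter
ball is disjoint from $B(z_1,R)$, whence $s>1$.

The only cell other than $V$ that meets $B(z,R)$ appears at time $t>s$, so
$U^k$ meets no cell but $V$. In particular $v_{s-1}$, which lies in $U^k$,
belongs to $V\sm N_{2k}$, and is therefore outside $B(z,n_{2k})$. Thus
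\[
U^k\subseteq B(z,n_{2k+1}+2r)\sm B(z,n_{2k}-2r).
\]
By \eqref{scales}, these annuli are disjoint and lie in
$B(z,n_K)\sm B(z,n_1)$.
\end{proof}

If (a) holds, we say that the ball has \df{type $j$}, taking the least such
$j$. Any other forward ball is a \df{rung ball}.

\subsection*{The ladder}

Shrink each clean ball about its centre, to radius $n_j$ if it has type $j$,
and to radius $r$ otherwise. Then replace each maximal run of consecutive balls
in the skeleton by its union. The skeleton becomes a sequence
\[
A_0,V_1,A_1,\dots,V_m,A_m.
\]
The $A_i$ are disjoint connected subsets of $G-M$, with $o\in A_0$ and
$w\in A_m$. The cell $V_i$ meets $A_{i-1}$ and $A_i$, and no other $A_k$. If
$A_i$ comes from a forward ball, then $V_i$ is the old cell of that ball.

For $1\le i\le m$, choose an edge $f_i$ from $A_i$ to $M$. Choose also an open
path $\gamma_i$ in $V_i$ from $A_{i-1}$ to $A_i$, with no interior vertex in
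either set. (For balls of type $j$, this choice is refined below.) If $A_i$
comes from a rung ball, let $U_i$ be \emph{any one} of the $J$ balls of
Lemma~\ref{dichotomy}(b), and choose an edge $g_i$ from $U_i$ to $M$.

We define a configuration $\om'$ by altering only the edges that meet the sets
$A_i$ and $U_i$. Of these, the following are open in $\om'$, and the rest are
closed:
\begin{itemize}
\item all edges with both ends in the same $A_i$, or in the same $U_i$;
\item the edges $f_i$ and $g_i$;
\item the first and last edges of each $\gamma_i$;
\item the open edges of $V_i$ that meet $U_i$.
\end{itemize}
The marks and the edges within $M$ are unchanged. Two properties of $\om'$
follow from the construction. (Where $U_i$ and $g_i$ are not defined, they are
to be omitted.)
\begin{enumerate}
\item[(P1)] For $i\ge1$, the open edges leaving $A_i$ are $f_i$, the last edge
of $\gamma_i$, and (if $i<m$) the first edge of $\gamma_{i+1}$.
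\item[(P2)] The only open edges that can leave
$(V_i\cup U_i)\sm(A_{i-1}\cup A_i)$ are $g_i$ and the first and last edges of
$\gamma_i$.
\end{enumerate}

The configuration $\om'$ contains some open paths that the ladder does not
need. We call them \df{spare arms}, and they are of two kinds.

Suppose first that $A_i=B(z,n_j)$ comes from a ball of type $j$. Trim the two
paths of Lemma~\ref{dichotomy}(a) so that only their first vertices lie in
$A_i$, and only their last vertices lie outside $B(z,n_{j+1})$. To define
$\gamma_i$, follow an open path from $A_{i-1}$ until it reaches $A_i$ or one of
these two paths, and in the latter case continue along that path to $A_i$. At
least one of the two paths then shares no edge with $\gamma_i$. Deleting its
first vertex leaves a spare arm, which starts at a neighbour of $A_i$ and has
at least $n_{j+1}-n_j$ vertices.

Secondly, let $b_{\mathrm r}$ be the number of rich balls. A cell outside the
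skeleton meets at most three of them, so we may choose
$\lceil b_{\mathrm r}/3\rceil$ distinct cells outside the skeleton that meet
rich balls. None of these cells meets a clean ball. In each, follow an open
path from a marked vertex towards $\bigcup_iA_i$, and stop just before it first
enters that set. If the marked vertex already lies in the set, take that vertex
alone. Reversed, this path is a spare arm that starts in or next to some $A_i$,
to which we assign it, and ends at a marked vertex.

The spare arms are open in $\om'$, and they lie in distinct cells. They use no
edge of $M$, of any $\gamma_i$ or of any $A_i$. They also avoid every $V_i$ for
which $U_i$ is defined.

\subsection*{Undoing the modification}

The \df{pattern} of $\om$ lists the kinds of the $b$ balls in order (rich,
backward, rung, or type $j$), and records which successive balls of the
skeleton are separated by a cell. Let $b_{\mathrm r}$, $b_{\mathrm b}$, $b_*$
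and $b_j$ be the numbers of balls of these kinds. The pattern determines $m$,
the indices for which $U_i$ is defined, and an upper bound for the size of each
$A_i$ and $U_i$. These bounds add up to
\begin{equation}\label{sigma}
\sigma=(b_{\mathrm r}+2)\nu(R)+(b_{\mathrm b}+2b_*)\nu(r)+\sum_jb_j\nu(n_j).
\end{equation}

The \df{description} of $A_i$ consists of the set itself, the states in $\om$
of the edges that meet it, the edge $f_i$ and the last edge of $\gamma_i$ (if
$i\ge1$), and the starting points of its spare arms. The description of $U_i$
consists of the set, the states in $\om$ of the edges that meet it, and $g_i$.

Number the edges at each vertex of $G$ once and for all. A connected set of at
most $s$ vertices meets at most $\Delta s$ edges, and it is the range of a walk
of at most $2s$ steps from any one of its vertices. Therefore, \emph{once one
vertex of the set is known}, its description can be read from a \df{code word}
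taken from a fixed list of at most $Q_0^s$ words, where $Q_0$ depends only on
$\Delta$. We take $Q_0$ large enough for each word to carry one extra bit, and
we put
\begin{equation}\label{Q}
Q=Q_0\eps^{-\Delta}.
\end{equation}

It remains to find one vertex of each set, and the next lemma does this at no
further cost.

\begin{lemma}\label{decode}
Fix $o$, $w$ and a pattern. There is a procedure that takes as input the states
of the edges and one code word for each of the sets $A_i$ and $U_i$, and that
has the following property. For every $\om$ with this pattern, and every choice
of the $U_i$, there are code words with which the procedure, applied to $\om'$,
returns the descriptions of all the $A_i$ and $U_i$. With the same code words,
it returns the same descriptions if any of the edges of the spare arms are
closed.
\end{lemma}

\begin{proof}
The procedure has stages $i=m,m-1,\dots,1$. At stage $i$ it finds a vertex of
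$A_i$, reads the description of $A_i$, and closes $f_i$. If $U_i$ is defined,
it then finds a vertex of $U_i$, reads the description of $U_i$, and closes
$g_i$. At the end it reads the description of $A_0$, using the vertex $o$. If
any instruction cannot be carried out, it returns nothing.

We now say how the vertices are found. Assume that the input is $\om'$, with
any subset of the edges of the spare arms closed, and that the earlier stages
have succeeded. Thus $f_k$ and $g_k$ are closed for all $k>i$.

\smallskip
\emph{Finding $A_i$.} Regard $H\cup\{o\}$ as a single root vertex, and let the
\df{core} be the $2$-edge-connected component of the root in the open graph.
All open paths from $w$ to the root enter the core at the same vertex $x$. The
procedure selects this vertex.

If $i<m$ then, by (P1) and (P2), the first edge of $\gamma_{i+1}$ is a bridge
that separates $w$ from the root. Let $e$ be the last edge of $\gamma_i$. The
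edges $f_i$ and $e$ continue to the root along edge-disjoint open paths, the
first through $M$ and the second through
$\gamma_i,A_{i-1},\dots,\gamma_1,A_0$. By (P1), a vertex of $A_i$ therefore
lies in the core if and only if it is joined within $A_i$, by edge-disjoint
paths, to the ends of $f_i$ and $e$. In particular these two ends lie in the
core. Any open path from $w$ to the root enters $A_i$ (or starts there) before
it meets the core, and it leaves $A_i$ by $f_i$ or $e$. Hence $x\in A_i$. This
characterization also shows that $x$ does not depend on the states of the spare
arms.

\smallskip
\emph{Finding $U_i$.} The edge $e$ is now known. Let $a$ be its end outside
$A_i$. Consider the open edges other than $e$ whose ends are both within
$G$-distance $L$ of $a$, and let $\mathcal G$ be the component of $a$ in the
graph that they form. A \df{terminal} is a vertex of $\mathcal G$ that lies in
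$H$ or is at $G$-distance exactly $L$ from $a$.

Root the tree of $2$-edge-connected components of $\mathcal G$ at the component
containing $a$, and call a bridge \df{live} if there is a terminal beyond it.
The procedure moves away from the root for as long as exactly one live bridge
leads onwards. We claim that exactly two live bridges lead onwards from the
component where it stops, and that one of them has its nearer end in $U_i$. The
extra bit of the code word says which one, with respect to a fixed ordering of
the edges, and the procedure selects that end.

To prove the claim we use the notation of Lemma~\ref{dichotomy}(b), with
$V=V_i$, $A_i=B(z,r)$ and $U_i=U^k$. Write $N=N_{2k}$, and note that
$a\in N_1\sm U_i$. Let $Z$ be the open component of $a$ within
$(N_K\cup U_i)\sm A_i$. This set lies in $B(z,n_{K+1})$, so it is part of
$\mathcal G$ and contains no terminal. No edge of $\mathcal G$ other than $e_K$
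and $g_i$ can leave it.

First, there is an open path in $Z$ from $a$ to $e_K$ that passes through
$U_i$. To see this, note that $\gamma_i$ crosses each $e_j$ exactly once, and
that $V\cap A_i\subseteq N_0$. In $\om$, an open path in $N$ from $U_i\cap N$
to $N_0$ must use $e_0$, so it meets $\gamma_i$ before entering $N_0$.
Following $\gamma_i$ from there gives a path in $N\sm A_i$ between $U_i$ and
$a$. Similarly, since $V\sm N$ is connected and contains $V\sm N_K$, there is
an open path in $N_K\sm N$ between $U_i$ and the inner end of $e_K$. These two
paths are disjoint, and they remain open in $\om'$. Starting from $a$ and from
$e_K$ respectively, cut them at their first vertices in $U_i$, and join them
inside $U_i$. This gives the required path, which we call $\pi$.

Secondly, $g_i$ and $e_K$ are live bridges of $\mathcal G$. A path of
$\mathcal G$ has at most $\nu(L)$ vertices. If it starts in $B(z,n_{K+1})$ and
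avoids $M$, it therefore stays in $B(z,R)$, and cannot reach $A_{i-1}$. By
(P2), any path of $\mathcal G$ from $U_i$ to $M$ that avoids $g_i$ would have
to reach $A_{i-1}$ first. Hence $g_i$ is a bridge. A cycle through $e_K$ would
cross the boundary of $Z$ a second time, necessarily at $g_i$, so $e_K$ is a
bridge also. An open path in $M$ from $g_i$ to $H$ reaches a terminal. So does
$\gamma_i$, followed backwards from $e_K$, since it cannot arrive at $A_{i-1}$
within $\mathcal G$.

All terminals lie beyond $g_i$ or $e_K$. The procedure therefore stops at the
component where the routes in the tree to these two bridges part, and exactly
two live bridges lead onwards from it. The path $\pi$ stays in the components
on the route to $e_K$. Consequently the live bridge leading towards $g_i$
separates $\pi$ from the end of $g_i$ in $M$. But $\pi$ is joined to that end
by a path consisting of edges of $U_i$ and the edge $g_i$. The bridge is one of
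these edges, and its nearer end lies in $U_i$. This proves the claim.

The two bridges are determined by the open graph on $Z$ together with $g_i$ and
$e_K$. None of this depends on the states of the spare arms.
\end{proof}

\subsection*{Counting}

\begin{proof}[Proof of Proposition \ref{key}]
Fix a pattern, and let $\mathcal E$ be the set of configurations $\om$ with
this pattern whose skeleton is directed from $o$ to $w$. Each such $\om$ admits
$J^{b_*}$ choices of the sets $U_i$. Each choice yields a configuration $\om'$
and a list $\rho$ of code words. By Lemma~\ref{decode}, the pair $(\om',\rho)$
determines $\om$ and the $U_i$. The configurations $\om$ and $\om'$ differ on
at most $\Delta\sigma$ edges, so $\P(\om)\le\eps^{-\Delta\sigma}\P(\om')$.
Writing $\mathcal E'_\rho$ for the set of all $\om'$ that arise with the list
$\rho$, we obtain
\begin{equation}\label{map}
J^{b_*}\P(\mathcal E)\le\eps^{-\Delta\sigma}\sum_\rho\P(\mathcal E'_\rho).
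\end{equation}
The sum has at most $Q_0^\sigma$ terms.

Fix $\rho$. For each possible output $\alpha$, let $\mathcal R_\alpha$ be the
event that the procedure returns $\alpha$ when given $\rho$. These events are
disjoint. The output $\alpha$ specifies the starting points of the spare arms.
Suppose that $\om'\in\mathcal E'_\rho\cap\mathcal R_\alpha$. The spare arms
guarantee the following events:
\begin{itemize}
\item for each ball of type $j$, that the specified vertex $x$ has
$|C_x|\ge n_{j+1}-n_j$;
\item for each of $\lceil b_{\mathrm r}/3\rceil$ further specified vertices
$x$, that $C_x$ is marked.
\end{itemize}
They do so using disjoint sets of edges and marks. By the last sentence of
Lemma~\ref{decode}, the states of the remaining edges guarantee
$\mathcal R_\alpha$. Apply (C) and \eqref{hyp}, and sum over $\alpha$, to find
that
\[
\P(\mathcal E'_\rho)\le\mu^{b_{\mathrm r}/3}\prod_j\phi(n_{j+1}-n_j)^{b_j}.
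\]
Together with \eqref{sigma}--\eqref{map} and the definitions of $q$ and $\mu$,
this gives
\[
\P(\mathcal E)\le Q^{2\nu(R)}\,16^{-b_{\mathrm r}}\,q^{b_{\mathrm b}}
\Bigl(\frac{q^2}{J}\Bigr)^{b_*}
\prod_j\Bigl(Q^{\nu(n_j)}\phi(n_{j+1}-n_j)\Bigr)^{b_j}.
\]

There are at least as many forward balls as backward balls, so we may multiply
the right side by $(16q)^{b_*+\sum_jb_j-b_{\mathrm b}}\ge1$. By \eqref{scales}
and the choice of $J$,
\[
\P(\mathcal E)\le Q^{2\nu(R)}\,16^{-(b_{\mathrm r}+b_{\mathrm b}+b_*)}
\prod_j2^{-(j+5)b_j}.
\]
Summed over the possible kinds of a single ball, these weights total at most
$\frac3{16}+\sum_{j\ge0}2^{-j-5}=\frac14$. A skeleton with $b$ balls besides
the end balls has at most $2^{b+1}$ placements of its cells, and two possible
directions. The probability of a given value of $b$ is therefore at most
$4Q^{2\nu(R)}2^{-b}$. Summing over the values of $b$ permitted by
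\eqref{length}, we obtain the proposition with $C=32Q^{2\nu(R)}$.
\end{proof}

\section*{Open Questions}

\begin{enumerate}
\item The third question of \cite{GHK} is not addressed here: is
$\pfin<\psurf$ when $d\ge3$?
\item Fix $\delta>0$. Close the edges of the infinite cluster, and then open
every closed edge independently with probability $\delta$. When $d=3$ and $p$
is close enough to $\pc$, is there again an infinite cluster? In high
dimensions the answer is yes \cite{ADKS}.
\item Our proof gives no explicit lower bound for $\pfin-\pc$. Can a useful one
be found when $d=3$?
\end{enumerate}

\end{document}
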